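\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\sign{\operatorname{sign}}
\def\rank{\operatorname{rank}}
\def\tr{\operatorname{tr}}
\def\Ad{\operatorname{Ad}}
\def\ad{\operatorname{ad}}
\def\Hom{\operatorname{Hom}}
\def\SO{\mathrm{SO}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\begin{document}

\title{Signatures of Covers of Topological 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Casson--Gordon signature inequality for prime power covers is proved
for topological 4-manifolds without any ribbon hypothesis. Applying it to
double branched covers, we show that the locally flat nonorientable 4-genus
of knots is unbounded, and takes every positive value on a sum of torus
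knots. The inequality also shows that the linking form homomorphism on the
topological rational homology cobordism group has a kernel of infinite rank.
By a second argument, for covers of composite order, we prove that
topologically homology cobordant lens spaces are homeomorphic.
\end{abstract}

\maketitle

\section{Introduction}

For a knot $K$ in $S^3$, the least first Betti number of a nonorientable
surface in $B^4$ with boundary $K$ is called the \emph{nonorientable
4-genus} of~$K$~\cite{MY}. We denote it by $\gamma(K)$ when the surfaces
are only required to be locally flat. Gilmer and Livingston~\cite{GL2} used
the linking form of the double branched cover to find knots with
$\gamma(K)\ge3$. Using Casson--Gordon signatures, they obtained arbitrarily
large lower bounds for \emph{ribbon} surfaces. Batson~\cite{Ba} proved that
the smooth nonorientable 4-genus is unbounded, and another proof was given
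in~\cite{OSS}. Both proofs use Heegaard Floer homology and do not apply to
locally flat surfaces, which can be smaller than smooth ones~\cite{FG}. As
far as we know, no knot has been shown to have $\gamma(K)>3$, and it has
been an open problem whether $\gamma$ is bounded.

The difficulty lies in the double cover $W$ of $B^4$ branched along the
surface. To estimate the signature of a further $p$-fold cover, one must
estimate its first homology. For a ribbon surface this homology is carried
by the boundary. For a general surface the usual estimate involves
$H_1(W;\F_p)$, which is not bounded in terms of the knot and the Betti
number of the surface. The infinite cyclic cover, by which Casson and
Gordon avoid this problem for slice disks, does not exist in the
nonorientable case.

In this paper, we solve the problem using a lemma that also appears in work of Cha and
Ko~\cite{CK}. They study a link through signatures computed in its prime
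power branched covers, viewed as rational homology spheres. Their
computation is possible because the pattern of a homology boundary link
provides integers with sum one, and a circulant matrix of prime power size
formed from such integers is nonsingular. In Section~\ref{sec:covers}, we
extract integers with sum one from an arbitrary pair $(W,Y)$ with
$H_1(W,Y)$ finite, however large that group may be. The circulant lemma
then shows that, among the extensions to $W$ of a prime power character
of~$Y$, at least one has no relative twisted first homology. This removes
the ribbon hypothesis from the signature inequality (see
Theorem~\ref{thm:inequality}).

In Section~\ref{sec:applications}, we apply the inequality to branched
covers. Let $T_q$ be the $(2,q)$ torus knot, and let $nT_q$ be the
connected sum of $n$ copies of it.

\begin{thm}\label{thm:genus}
For every $n\ge1$ and every odd $q\ge7n$, we have $\gamma(nT_q)=n$. For
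every odd $q\ge7$ and every $n\ge1$, we have
$\gamma(nT_q)\ge n(4q-27)/(4q+27)$.
\end{thm}

By computing signatures along a covering link, we also produce
algebraically slice knots of any genus $g$ which bound no surface,
orientable or not, with first Betti number less than~$2g$ (see
Theorem~\ref{thm:seifert}).

Next we consider the group $\Theta$ of rational homology 3-spheres modulo
\emph{topological} rational homology cobordism. Linking forms define a
homomorphism from $\Theta$ to the Witt group $W(\Q/\Z)$, which is a torsion
group. Whether it is injective is a question discussed by Kim and
Livingston~\cite{KL}, and to our knowledge it has remained open. We show
that the kernel has infinite rank (see Theorem~\ref{thm:cobordism}). For
example, no nonzero multiple of $L(9,1)$ bounds a topological rational
homology ball.

The circulant lemma is false for composite sizes. For this reason, the
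signature argument of Gilmer and Livingston~\cite{GL1} classifies lens
spaces up to topological homology cobordism when the order of the
fundamental group is a prime power, but not in general; see
also~\cite{CR}. In the smooth category the restriction was removed by gauge
theory, in the work of Fintushel and Stern~\cite{FS}, Mati\'c~\cite{Ma} and
Ruberman~\cite{Ru}. We know of no earlier solution of the topological
problem. We settle it by a second argument, which carries out their count
of reducible flat connections in finite dimensions.

\begin{thm}\label{thm:lens}
If two 3-dimensional lens spaces are topologically integral homology
cobordant, then there is an orientation preserving homeomorphism between
them.
\end{thm}

Both arguments depend on being in dimension four, where duality and the
Euler characteristic determine the size of twisted homology from its part
of degree at most one.

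\section{Signatures of prime power covers}\label{sec:covers}

The goal of this section is to bound the signatures of a rational homology
sphere in terms of the second Betti number of any 4-manifold that it
bounds.

All manifolds of dimension three and four in our statements are compact,
oriented and topological, and all surfaces are locally flat. Such a surface
has a normal bundle~\cite{FQ}, and a compact manifold with its boundary has
the homotopy type of a finite simplicial pair. By a \emph{character} of a
space we mean a homomorphism $\chi$ of finite order from its first homology
to the unit circle. We write $\C_\chi$ for the associated local system and
put $\eta(Y,\chi)=\dim H_1(Y;\C_\chi)$. For a 4-manifold $W$, let
$\sign_\chi W$ be the signature of the hermitian intersection form on
$H_2(W;\C_\chi)$.

If $W$ is closed, then $\sign_\chi W=\sign W$. Indeed both are bordism
invariants, and the reduced oriented topological bordism groups of a finite
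cyclic group are torsion. By Novikov additivity, the Casson--Gordon
invariant $\sigma(Y,\chi)$ of~\cite{CG} can therefore be computed from any
topological 4-manifold $W$ with boundary $Y$ over which $\chi$ extends:
\begin{equation}\label{eq:defect}
\sigma(Y,\chi)=\sign_\chi W-\sign W .
\end{equation}
Here we have fixed a choice of overall sign. The invariant is additive
under disjoint union and connected sum, changes sign with the orientation,
and vanishes for the trivial character.

We use the circulant lemma of Cha and Ko~\cite[Lemma~2.1]{CK} in the
following form.

\begin{lem}\label{lem:circulant}
Let $n$ be a power of a prime $p$, and let $c_0,\ldots,c_{n-1}$ be integers
with sum one. Then $\sum_k c_k\zeta^k\ne0$ for every $n$-th root of
unity~$\zeta$.
\end{lem}

These numbers are the eigenvalues of their circulant matrix. The lemma can
also be seen directly: the minimal polynomial of $\zeta$ takes the value
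$p$ or $0$ at~$1$, so it cannot divide $\sum_k c_kt^k$.

The next lemma is the main step. The identity \eqref{eq:norm} in its proof
is familiar from proofs of Furtw\"angler's principal ideal
theorem~\cite{Fu}.

\begin{lem}\label{lem:extension}
Let $(W,Y)$ be a pair of connected finite complexes with $H_1(W,Y)$ finite.
Suppose that $\chi_0$ is a character of $Y$ of prime power order which
extends over~$W$. Then it has an extension $\chi$ such that
$H_1(W,Y;\C_\chi)=0$.
\end{lem}

\begin{proof}
Let $H=H_1(W)$, and let $G\subset H$ be the image of $H_1(Y)$. Then
$H/G\cong H_1(W,Y)$, and $\chi_0$ is a character of~$G$. Let $N=|H/G|$. Up
to homotopy, $W$ is obtained from $Y$ by attaching loops $x_1,\ldots,x_r$
at a basepoint, followed by cells of higher dimension. We may assume that
$r>0$. The relative cellular chain complex over $\Z[H]$ ends with
$$
C_2\xrightarrow{\ \partial\ }\Z[H]^r\longrightarrow0 .
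$$
After applying the augmentation $\epsilon\colon\Z[H]\to\Z$, the image of
$\partial$ becomes a subgroup of index $N$ in~$\Z^r$. Choose $r$ elements
of $C_2$ whose boundaries augment to a basis of this subgroup. Let $A$ be
the $r\times r$ matrix over $\Z[H]$ whose rows are these boundaries, and
let $D=\det A$. Changing the sign of a row if necessary, we have
$\epsilon(D)=N$.

Denote reduction to $\Z[H/G]$ by a bar. Since $\pi_1(Y)$ maps trivially to
$H/G$, the reduction of $\partial$ is the second boundary map of the
complex $W/Y$ with coefficients in $\Z[H/G]$. The first boundary map of
that complex sends the $j$-th loop to $\bar x_j-1$. Hence $\bar A$
annihilates the column vector $(\bar x_j-1)$. Multiplying by the adjugate,
we obtain $\bar D(\bar x_j-1)=0$ for all~$j$. The $\bar x_j$ generate
$H/G$, so all coefficients of $\bar D$ are equal. Since $\epsilon(D)=N$,
\begin{equation}\label{eq:norm}
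\bar D=\sum_{b\in H/G}b .
\end{equation}

Write $D=\sum_{g\in H}d_g\,g$. Comparing the coefficients of the identity
in \eqref{eq:norm} gives $\sum_{g\in G}d_g=1$. The extensions of $\chi_0$
form a coset of the character group of $H/G$, and they all have finite
order. By the orthogonality of characters,
$$
\sum_{\chi|_G=\chi_0}\chi(D)=N\sum_{g\in G}d_g\,\chi_0(g).
$$
The right hand side is nonzero by Lemma~\ref{lem:circulant}. Thus
$\chi(D)\ne0$ for some extension~$\chi$. For this $\chi$ the map $\partial$
is onto with coefficients in $\C_\chi$, as required.
\end{proof}

We remark that most extensions may fail. Let $W$ be the wedge of $r$ copies
of the presentation complex of $\langle x\mid x^p\rangle$, and let $Y$ be a
loop representing the product of the generators. If $\chi$ is nontrivial on
$Y$ and on exactly $k$ of the generators, then $H_1(W,Y;\C_\chi)$ has
dimension $k-1$.

We now obtain the following result. Part~(1) is a standard count going back
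to Gilmer~\cite{G}. For a finite abelian group $G$, write
$d_p(G)=\dim G\otimes\F_p$.

\begin{thm}\label{thm:inequality}
Let $W$ be a connected topological 4-manifold with $b_1(W)=0$ whose
boundary $Y$ is a rational homology sphere, and let $p$ be a prime.
\begin{enumerate}
\item The characters $\chi$ of $Y$ which satisfy $\chi^p=1$ and extend over
$W$ form an $\F_p$-vector space of dimension at least
$\frac12\bigl(d_p(H_1(Y))-b_2(W)\bigr)$.
\item If $\chi$ is a nontrivial character of $Y$ of $p$-power order which
extends over~$W$, then
$$
|\sigma(Y,\chi)+\sign W|\le b_2(W)+1+\eta(Y,\chi).
$$
\end{enumerate}
\end{thm}

\begin{proof}
Let $G$ be the image of $H_1(Y)$ in the finite group $H_1(W)$. The space in
(1) has dimension $d_p(G)$. By duality, the kernel of $H_1(Y)\to G$ is
isomorphic to the image of $H^2(W)\to H^2(Y)$. On torsion subgroups this
map is the restriction
$$
\Hom(H_1(W),\Q/\Z)\longrightarrow\Hom(H_1(Y),\Q/\Z),
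$$
whose image is isomorphic to~$G$. Modulo torsion, $H^2(W)$ is generated by
$b_2(W)$ elements. Hence $d_p(H_1(Y))\le2d_p(G)+b_2(W)$, which proves~(1).

For (2), choose the extension given by Lemma~\ref{lem:extension} and denote
it again by~$\chi$. Let $h_i=\dim H_i(W;\C_\chi)$. Then $h_0=0$ since
$\chi$ is nontrivial, and $h_4=0$ since $Y$ is nonempty. The vanishing of
$H_1(W,Y;\C_\chi)$ gives $h_1\le\eta(Y,\chi)$, and by duality it gives
$h_3=0$. Since $b_3(W)=b_1(W,Y)=0$, the Euler characteristic of $W$ is
$1+b_2(W)$. Therefore
$$
|\sign_\chi W|\le h_2=1+b_2(W)+h_1\le1+b_2(W)+\eta(Y,\chi),
$$
and (2) follows from~\eqref{eq:defect}.
\end{proof}

\section{Application to surfaces and homology cobordism}
\label{sec:applications}

\subsection*{Nonorientable surfaces in the 4-ball}
Let $F$ be a connected surface in $B^4$, orientable or not, bounded by a
knot. Let $W$ be the double cover of $B^4$ branched along~$F$. It is well
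known that
\begin{equation}\label{eq:double}
b_1(W)=0,\qquad b_2(W)=b_1(F).
\end{equation}
We recall the reason. The group of the exterior of $F$, modulo the square
of a meridian, is $\pi_1(W)\rtimes\Z/2$. Its abelianization is generated by
the meridian. So if $\tau$ is the covering involution, $1-\tau$ is onto on
$H_1(W)$. Since $(1-\tau)^2=0$ modulo~$2$, we have $H_1(W;\F_2)=0$. Thus
$b_1(W)=b_3(W)=0$, and \eqref{eq:double} follows because $W$ has Euler
characteristic $1+b_1(F)$.

Let $\Lambda_q$ be the lens space $L(q,1)$, viewed as surgery on the
unknot. If $\chi$ sends the meridian to $e^{2\pi ix}$ with $0<x<1$, then by
\cite[Lemma~3.1]{CG},
\begin{equation}\label{eq:lens}
\sigma(\Lambda_q,\chi)=2qx(1-x)-1
\end{equation}
for one of the two orientations of $\Lambda_q$, which we fix.

\begin{lem}\label{lem:sum}
Let $q\ge6$, let $p$ be a prime dividing $q$, and put
$$
c=\frac{q(p^2-1)}{6p^2}-\frac{p-1}{p}.
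$$
Let $Y$ be the connected sum of $n$ copies of $\Lambda_q$ and a rational
homology sphere whose first homology has order prime to~$p$. Suppose that
$Y$ bounds a connected 4-manifold $W$ with $b_1(W)=0$ and $b_2(W)=h<n$.
Then $c>0$ and $h\ge c\,\lceil(n-h)/2\rceil$.
\end{lem}

\begin{proof}
We have $c>0$ because $q(p+1)>6p$. A character with $\chi^p=1$ is trivial
on the last summand. It is described by coordinates $x_1,\ldots,x_n$ in
$\{0,1/p,\ldots,(p-1)/p\}$, one for each lens space. If exactly $k>0$
coordinates are nonzero, then $\eta(Y,\chi)=k-1$ by the Mayer--Vietoris
sequence, since a lens space is acyclic for a nontrivial character.

Let $\mathcal E$ be the space of such characters which extend over~$W$. For
$\chi\in\mathcal E$ nontrivial, Theorem~\ref{thm:inequality}(2) gives
$\sigma(Y,\chi)\le2h+k$. By \eqref{eq:lens}, this says that
\begin{equation}\label{eq:coordinates}
\sum_{x_i\ne0}\bigl(qx_i(1-x_i)-1\bigr)\le h .
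\end{equation}
This also holds for the trivial character. Let $s$ be the number of
coordinates which do not vanish identically on~$\mathcal E$. By
Theorem~\ref{thm:inequality}(1), $s\ge\dim\mathcal E\ge(n-h)/2$. Each of
these coordinates takes its $p$ values equally often on $\mathcal E$, and
the mean of $x(1-x)$ over these values is $(p^2-1)/6p^2$. Averaging
\eqref{eq:coordinates} over $\mathcal E$, we obtain $sc\le h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
The knot $T_q$ bounds a M\"obius band, so $\gamma(nT_q)\le n$. Suppose that
$nT_q$ bounds a connected surface with first Betti number $h<n$. Up to
orientation, the double branched cover of $nT_q$ is the connected sum of
$n$ copies of~$\Lambda_q$. By \eqref{eq:double}, Lemma~\ref{lem:sum}
applies with any prime $p$ dividing~$q$. Since $p\ge3$, we have
$c>4q/27-1$.

If $q\ge7n$, then $h\ge c>n-1$, a contradiction. In general the lemma gives
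$h\ge c(n-h)/2$. Hence $h\ge cn/(c+2)\ge n(4q-27)/(4q+27)$.
\end{proof}

The lower bound need not come from the Seifert form, as the next theorem
shows.

\begin{thm}\label{thm:seifert}
Let $V$ be a Seifert matrix of a knot, let $p$ be an odd prime, and let $d$
be the nullity of $V+V^T$ over~$\F_p$. Then there is a knot with Seifert
matrix $V$ such that every connected surface which it bounds in $B^4$ has
first Betti number at least~$d$.
\end{thm}

\begin{proof}
Realize $V$ by a disk with bands, with boundary $K_0$, and let $\kappa_i$
be a small circle linking the $i$-th band. Let $K$ be obtained by tying a
knot $J$ into every band without changing the framings. Then $K$ has
Seifert matrix~$V$. Let $Y_0$ and $Y$ be the double branched covers of
$K_0$ and~$K$.

The preimage of $\bigcup\kappa_i$ in $Y_0$ is a covering link, with two
components over each~$\kappa_i$. Its components generate $H_1(Y_0)$, which
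is presented by $V+V^T$. The manifold $Y$ is obtained by replacing a
tubular neighborhood of each component $\tilde\kappa$ by the exterior
of~$J$. This identifies $H_1(Y)$ with $H_1(Y_0)$. For a character $\chi$ of
order~$p$, the satellite formula (see \cite{Li} and~\cite{Ch}) gives
$$
\sigma(Y,\chi)=\sigma(Y_0,\chi)\pm
\sum_{\tilde\kappa}\sigma_J(\chi(\tilde\kappa)),
$$
where $\sigma_J$ is the Levine--Tristram signature and the sign depends
only on conventions. Also $\eta(Y,\chi)=\eta(Y_0,\chi)$ by the
Mayer--Vietoris sequence, because the Alexander polynomial of $J$ does not
vanish at $p$-th roots of unity.

Take $J=rT_p$. At the nontrivial $p$-th roots of unity, the values of
$\sigma_J$ have the same sign and have absolute value at least~$2r$. Hence
$|\sigma(Y,\chi)|\ge2r-|\sigma(Y_0,\chi)|$ for every $\chi$ of order~$p$.
Choose $r$ so that
$$
2r>2d+|\sigma(Y_0,\chi)|+\eta(Y_0,\chi)
$$
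for all these finitely many characters.

Suppose that $K$ bounds a connected surface with first Betti number $h<d$.
By \eqref{eq:double} and Theorem~\ref{thm:inequality}(1), some $\chi$ of
order $p$ extends over the double branched cover of~$B^4$. Then
$|\sigma(Y,\chi)|\le2h+1+\eta(Y_0,\chi)$ by
Theorem~\ref{thm:inequality}(2). This contradicts the choice of~$r$.
\end{proof}

For example, let $V$ be the block sum of $g$ copies of
$\left[\begin{smallmatrix}0&2\\1&0\end{smallmatrix}\right]$ and let $p=3$.
Then $d=2g$. We obtain an algebraically slice knot of genus $g$ whose
Seifert surface minimizes the first Betti number among all surfaces
in~$B^4$.

\subsection*{Rational homology cobordism}
Lemma~\ref{lem:sum} applies equally to 4-manifolds which are not branched
covers.

\begin{thm}\label{thm:cobordism}
If $q_1,q_2,\ldots$ are pairwise coprime integers, all at least~$6$, then
the lens spaces $L(q_i,1)$ are linearly independent in~$\Theta$. In
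particular, the kernel of $\Theta\to W(\Q/\Z)$ contains a free abelian
group of infinite rank.
\end{thm}

\begin{proof}
Suppose that a connected sum $\sum n_i\Lambda_{q_i}$ bounds a topological
rational homology ball, and that $n_j\ne0$. Reversing the orientation if
necessary, assume $n_j>0$. Apply Lemma~\ref{lem:sum} with $q=q_j$, $n=n_j$
and $h=0$. It gives $0\ge c\lceil n/2\rceil>0$, a contradiction.

For the last assertion, take the squares of the odd primes. The linking
form of $L(p^2,1)$ is metabolic, since the subgroup of order $p$ is its own
annihilator.
\end{proof}

We remark that this argument does not decide whether $L(3,1)$ and $L(5,1)$
have finite order in~$\Theta$.

\subsection*{Homology cobordism of lens spaces}
In this subsection we allow characters of arbitrary finite order.
Theorem~\ref{thm:lens} will follow from the next result.

\begin{thm}\label{thm:composite}
Let $W$ be a topological integral homology cobordism between rational
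homology spheres $Y_0$ and~$Y_1$. Let $\chi$ be a character of $W$ with
$\eta(Y_0,\chi)=\eta(Y_1,\chi)=0$. Then
$\sigma(Y_0,\chi)=\sigma(Y_1,\chi)$.
\end{thm}

Since $\sign W=0$, we must show that $\sign_\chi W=0$. We may assume that
$\chi$ is nontrivial, so that $H_*(\partial W;\C_\chi)=0$. If $\chi$ has
order two, then Lemma~\ref{lem:extension} applied to $(W,Y_0)$ gives
$H_1(W;\C_\chi)=0$. By duality and the Euler characteristic,
$H_*(W;\C_\chi)=0$, and we are done. From now on $\chi$ has order at least
three.

As in \cite{FS,Ma,Ru}, we will show that a nonzero signature would produce
a compact moduli space with only one reducible point. Since $W$ has no
smooth structure, we use a simplicial model. In place of the
anti-self-duality equation, we discard a negative definite part of the
obstruction bundle. This device is borrowed from the work of Borisov and
Joyce~\cite{BJ} on Calabi--Yau fourfolds; see also~\cite{OT}. No results of
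these papers are needed.

Replace $W$, $Y_0$ and $Y_1$ by a homotopy equivalent finite simplicial
complex and two disjoint subcomplexes, denoted by the same letters, and
write $\partial W=Y_0\sqcup Y_1$. Order the vertices. Fix a simplicial
chain $z$ representing the fundamental class in $H_4(W,\partial W)$.
Identify the unit circle with $\SO(2)\subset\SO(3)$. Then
$\mathfrak{so}(3)=\R\oplus\C$, where the circle acts trivially on $\R$ and
by multiplication on~$\C$.

A \emph{field} $A$ assigns an element $A_{uv}\in\SO(3)$ to every oriented
edge, with $A_{vu}=A_{uv}^{-1}$. We put $A_{uu}=1$. The field is
\emph{flat} if $A_{uv}A_{vw}A_{wu}=1$ for every triangle. A function $g$
from the vertices to $\SO(3)$ acts on fields by
$A_{uv}\mapsto g_uA_{uv}g_v^{-1}$.

Fix a flat $\SO(2)$-valued field $A^0$ with holonomy~$\chi$, and let
$\mathcal A$ be the closed manifold of fields which agree with $A^0$
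on~$\partial W$. Let $\Gamma$ be the group of functions $g$ whose
restriction to each $Y_i$ is a constant in $\SO(2)$. Let $\Gamma_0$ be the
subgroup on which the constant on $Y_0$ is~$1$. Since $W$ is connected,
$\Gamma_0$ acts freely on~$\mathcal A$. Thus $X=\mathcal A/\Gamma_0$ is a
closed smooth manifold, and the constant functions give an action of
$\SO(2)$ on it. Let $R\subset X$ be the compact set of classes of flat
fields. The point $x_0=[A^0]$ of $R$ is fixed by the action.

\begin{lem}\label{lem:free}
The circle acts freely on $R-\{x_0\}$.
\end{lem}

\begin{proof}
Suppose that $t\ne1$ fixes the class of a flat field~$A$. Then the holonomy
of~$A$, based at a vertex of~$Y_0$, commutes with~$t$. So it lies in
$\mathrm O(2)\subset\SO(3)$. It equals $\chi$ on $Y_0$, and
$H_1(Y_0)\to H_1(W)$ is onto. Hence it lies in $\SO(2)$ and equals $\chi$
on~$W$.

It follows that $A=g\cdot A^0$ for a function $g$ which is $1$ at the base
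vertex. On $Y_i$ this function preserves~$A^0$. Its values there commute
with a rotation of order at least three, so they lie in $\SO(2)$, and
therefore they are constant. Thus $g\in\Gamma_0$.
\end{proof}

Let $C^k$ be the Euclidean space of $\mathfrak{so}(3)$-valued functions on
the $k$-simplices of $W$ which vanish on~$\partial W$. The group $\Gamma$
acts orthogonally on $C^k$ through its value at the first vertex of a
simplex. For $A\in\mathcal A$ define $d_A\colon C^k\to C^{k+1}$, and a
quadratic form $Q_A$ on~$C^2$, by
\begin{align*}
(d_Ac)(v_0\cdots v_{k+1})&=\Ad(A_{v_0v_1})\,c(v_1\cdots v_{k+1})
+\sum_{i\ge1}(-1)^ic(v_0\cdots\hat v_i\cdots v_{k+1}),\\
Q_A(c)&=\sum z(v_0\cdots v_4)\,
\bigl\langle c(v_0v_1v_2),\Ad(A_{v_0v_2})\,c(v_2v_3v_4)\bigr\rangle .
\end{align*}
If $A$ is flat, then $(C^*,d_A)$ computes $H^*(W,\partial W;\ad A)$, and on
cocycles $Q_A$ is the cup product form. For $A$ near the flat fields,
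define its curvature $F_A\in C^2$ by
$$
F_A(uvw)=\log(A_{uv}A_{vw}A_{wu}).
$$
All these objects are smooth in $A$ and equivariant under~$\Gamma$.

The next lemma is a simplicial substitute for the Chern--Weil identity. The
projection used in its proof is a standard one for almost flat bundles
(compare~\cite{CGM}).

\begin{lem}\label{lem:isotropic}
Suppose that $A_n\in\mathcal A$ converges to a flat field $A$, that
$F_{A_n}\ne0$, and that $F_{A_n}/|F_{A_n}|$ converges to~$f$. Then $d_Af=0$
and $Q_A(f)=0$.
\end{lem}

\begin{proof}
Let $y_u$ be the barycentric coordinates on $W$, and put
$\lambda_u=y_u/(\sum_vy_v^2)^{1/2}$. For a field~$B$, consider at each
point of $W$ the symmetric matrix with $3\times3$ blocks
$\lambda_u\lambda_vB_{uv}$. Suppose that $B$ is flat on a simplex $\Delta$,
and let $v$ be a vertex of~$\Delta$. Over $\Delta$ the matrix is then the
orthogonal projection onto the space of vectors
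\begin{equation}\label{eq:sections}
(\lambda_uB_{uv}\xi)_u,\qquad\xi\in\R^3 .
\end{equation}
So for $B$ near the flat fields, the matrix has three eigenvalues near $1$
and all others near~$0$. Let $\Pi_B$ be the spectral projection for the
first three. It is smooth in~$B$, continuous on~$W$, and smooth on each
simplex.

The image of $\Pi_B$ is a bundle with the connection $\Pi_B\circ d$. Its
curvature $\Omega_B$ is a 2-form on each simplex, compatible with
restriction to faces. If $B$ is flat on~$\Delta$, then the sections
\eqref{eq:sections} are parallel, because $\sum\lambda_u\,d\lambda_u=0$.
Hence $\Omega_B$ vanishes on~$\Delta$. Moreover, since every field is flat
on an edge, parallel transport along the edge from $v$ to $u$ is
always~$B_{uv}$.

Over $\partial W$, the projection $\Pi_B$ does not depend on
$B\in\mathcal A$. By the transgression formula and Stokes' theorem,
$\int_z\tr(\Omega_B\wedge\Omega_B)$ is locally constant in~$B$. It vanishes
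for $B=A$, and hence for $B=A_n$ with $n$ large.

Let $\epsilon_n=|F_{A_n}|$, and let $\Delta$ be a simplex with first
vertex~$v$. On $\Delta$, the function $g_u=(A_n)_{vu}$ carries $A_n$ to the
field with value $1$ on the edges at~$v$, and value $\exp F_{A_n}(vuw)$ on
each remaining edge $uw$ with $u<w$. This changes the projection only by a
constant conjugation. After this change, the connection on $\Delta$ depends
smoothly on these values of $F_{A_n}$, and it is flat when they vanish.
Therefore $\Omega_{A_n}/\epsilon_n$ converges, with all derivatives on each
simplex, to a 2-form $\omega$ with values in the flat bundle $\ad A$. This
form is closed by the Bianchi identity, vanishes on $\partial W$, and
satisfies $\int_z\tr(\omega\wedge\omega)=0$.

On a triangle there is a frame in which the connection form of $A_n$ is
$O(\epsilon_n)$. The holonomy around the boundary is thus
$1\pm\int\Omega_{A_n}+O(\epsilon_n^2)$, with a universal sign. It is also
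$\exp F_{A_n}$. Hence integration over triangles sends $\omega$ to $\pm f$,
and $d_Af=0$ by Stokes' theorem. Integration induces a product preserving
isomorphism from the cohomology of piecewise smooth forms to simplicial
cohomology (see \cite[Chapter~2]{Du}; the proof is the same for flat
coefficients). So $Q_A(f)$ is a multiple of
$\int_z\tr(\omega\wedge\omega)=0$.
\end{proof}

\begin{lem}\label{lem:section}
There are an invariant open neighborhood $U$ of $x_0$ in~$X$, a smooth
equivariant vector bundle $\mathcal V$ over~$U$, and a smooth equivariant
section $s$ with the following properties.
\begin{enumerate}
\item The zero set of $s$ is a compact subset of $R$ containing~$x_0$.
\item As representations of the circle,
$T_{x_0}X\cong\R^l\oplus\C^\alpha$ and
$\mathcal V_{x_0}\cong\R^l\oplus\C^\beta$, where
$2(\beta-\alpha)=\sign_\chi W$. The derivative of $s$ at $x_0$ is an
isomorphism on the summands~$\R^l$.
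\end{enumerate}
\end{lem}

\begin{proof}
Let $A\in\mathcal A$ be flat, and put $h^k=\dim H^k(W;\ad A)$. On $Y_i$ we
have $\ad A=\R\oplus\C_\chi$, whose cohomology is $\R$ in degrees $0$ and
$3$ and is zero otherwise. It follows that
$H^2(W,\partial W;\ad A)\cong H^2(W;\ad A)$, so the cup product form is
nonsingular. Let $b_\pm(A)$ be its positive and negative indices.

By duality and the sequence of the pair,
$$
h^3=\dim H^1(W,\partial W;\ad A)=h^1+2-h^0 .
$$
Since $h^4=0$ and the Euler characteristic of $W$ is zero,
\begin{equation}\label{eq:btwo}
b_+(A)+b_-(A)=h^2=2(h^1+1-h^0).
\end{equation}
The relative cohomology has dimension $h^1$ in degree three, dimension
$h^0$ in degree four, and vanishes in higher degrees. Counting dimensions
from the top of the complex $C^*$, we find that $\rank(d_A|_{C^2})+h^1-h^0$
is independent of~$A$. Define
$$
\nu_\pm(A)=\rank(d_A|_{C^2})+b_\pm(A).
$$
By \eqref{eq:btwo}, the sum $\nu_+(A)+\nu_-(A)$ is independent of the flat
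field~$A$.

For $m>0$ consider the quadratic form
$$
S_{A,m}(c)=Q_A(c)-m|d_Ac|^2+m^{-1}|c|^2
$$
on $C^2$, which decreases as $m$ increases. For flat $A$ it has two
properties.
\begin{enumerate}
\item[(a)] For every $m$, it is positive definite on a subspace of
codimension $\nu_-(A)$. Indeed, take the cocycles whose classes lie in a
maximal positive subspace of the cohomology.
\item[(b)] For large $m$, it is negative definite on a subspace of
dimension $\nu_-(A)$. Indeed, take the sum of a complement of the cocycles
and a lift of a maximal negative subspace of the cohomology. On the unit
sphere of this sum, $Q_A$ is negative wherever $d_A$ vanishes, and the
claim follows by compactness.
\end{enumerate}
Negative definiteness on a fixed subspace is an open condition on~$A$. So
(a) and (b) show that $\nu_-$ is lower semicontinuous on~$R$. Replacing
$Q_A$ by $-Q_A$ shows the same for~$\nu_+$. As their sum is constant, both
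are locally constant.

Let $R_0$ be the open and closed subset of $R$ on which
$\nu_-=\nu_-(A^0)$. By compactness and monotonicity in~$m$, a single $m$
satisfies (b) for all fields over~$R_0$. Fix it. Then $S_{A,m}$ is
nonsingular of negative index $\nu_-(A^0)$ over~$R_0$, and hence over an
invariant neighborhood $U$ of $R_0$ with $U\cap R=R_0$. Let
$N_A\subset C^2$ be the sum of its negative eigenspaces. The spaces
$C^2/N_A$ descend to a bundle $\mathcal V$ over~$U$, and $F_A$ defines a
section~$s$.

We claim that $s^{-1}(0)=R_0$ after shrinking~$U$. Otherwise there are
fields $A_n$, converging to a field $A$ over~$R_0$, with
$0\ne F_{A_n}\in N_{A_n}$. A subsequence of $F_{A_n}/|F_{A_n}|$ converges
to a unit vector $f\in N_A$. By Lemma~\ref{lem:isotropic},
$S_{A,m}(f)=m^{-1}>0$, which is impossible. This proves~(1).

At $A^0$ the complex splits as $C^*_\R\oplus C^*_\C$. The operator
$d=d_{A^0}$ and the form $S_{A^0,m}$ respect this splitting. Statement (a)
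holds on each summand. The total negative index is $\nu_-(A^0)$, so the
resulting upper bound for the negative index is attained on each summand.
The tangent space of $\mathcal A$ is~$C^1$, and the derivative of the
curvature is~$d$.

Consider the real summand first. The group $H^1(W,\partial W;\R)$ is
spanned by the coboundary of a function which is $0$ on $Y_0$ and $1$
on~$Y_1$. So the real part of the tangent space of the $\Gamma_0$-orbit
consists of all cocycles in~$C^1_\R$. Since $H^2(W,\partial W;\R)=0$, the
map $d$ identifies the fixed part of $T_{x_0}X$ with the space of cocycles
in~$C^2_\R$. The form $S_{A^0,m}$ is positive on this space. By dimension,
the space is a complement of $N_{A^0}\cap C^2_\R$. Thus the derivative of
$s$ is an isomorphism on the fixed parts.

For the complex summand, let $a=\dim_\C H^1(W,\partial W;\C_\chi)$, let
$r=\rank_\C(d|_{C^1_\C})$, and let $b^\chi_\pm$ be the indices of the
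hermitian form on $H^2(W,\partial W;\C_\chi)$. The complex part of
$T_{x_0}X$ is $C^1_\C/dC^0_\C$, so $\alpha=r+a$. Also
$$
\beta=\dim_\C C^2_\C-\rank_\C(d|_{C^2_\C})-b^\chi_-=r+b^\chi_+ .
$$
By \eqref{eq:btwo}, with $h^0=1$ and $h^1=2a$, we have
$b^\chi_++b^\chi_-=2a$. Hence $2(\beta-\alpha)=b^\chi_+-b^\chi_-$, which
proves~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:composite}]
Suppose that $\sign_\chi W\ne0$. Reversing the orientation if necessary, we
may assume that $k=\alpha-\beta>0$ in Lemma~\ref{lem:section}. Near $x_0$
the action is linear, with weights $0$ and~$1$. By Lemma~\ref{lem:free}, we
can therefore shrink $U$ so that the action is free outside its fixed set.
The only fixed zero of $s$ is~$x_0$.

In an equivariant chart at $x_0$, add to $s$ a small complex linear map
$\C^\alpha\to\C^\beta$, multiplied by an invariant cutoff function. This
does not change $s$ on the fixed set, and for a generic choice it makes the
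derivative at $x_0$ onto. The section is now transverse to zero near~$x_0$,
and its other zeros lie in the free part. By ordinary transversality on the
quotient of the free part, a further small equivariant perturbation,
compactly supported in that part, makes it transverse everywhere.

The zero set is then a closed smooth manifold $Z$ of dimension~$2k$. The
circle acts on $Z$ freely except at one fixed point, where the tangent
representation is~$\C^k$. Remove an invariant open ball about that point
and divide by the action. We obtain a compact manifold with boundary
$\C P^{k-1}$, together with a circle bundle extending the Hopf bundle. The
$(k-1)$-st power of its second Stiefel--Whitney class must evaluate to zero
on the boundary. But it evaluates to $1$ modulo $2$ on $\C P^{k-1}$. This
contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lens}]
A lens space has finite fundamental group, so $\eta$ vanishes for all its
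characters. By Theorem~\ref{thm:composite}, the two lens spaces have the
same invariants $\sigma$ under the identification of their first homology
groups given by the cobordism. These invariants determine the lens space by
a theorem of Atiyah, Bott and Milnor~\cite{AB}. We include a short argument
for dimension three.

Let the order be $n$, which we may assume is greater than two. Write the
two spaces as oriented quotients of $S^3\subset\C^2$, with corresponding
generators acting with weights $(u,v)$ and $(u',v')$. By
\cite[Proposition~2.12]{APS} and Fourier inversion, the invariants $\sigma$
of the first space determine the values
$$
\frac{(1+x^u)(1+x^v)}{(1-x^u)(1-x^v)}
$$
at all $n$-th roots of unity $x\ne1$. Equating these with the corresponding
values for $(u',v')$ and clearing denominators gives
$$
(x^u+x^v)(1+x^{u'+v'})=(x^{u'}+x^{v'})(1+x^{u+v}).
$$
This also holds for $x=1$, so it holds in $\Z[x]/(x^n-1)$. The monomial
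$x^u$ must appear on the right. Hence $u\equiv u'$, $u\equiv v'$,
$u'\equiv-v$ or $v'\equiv-v$ modulo~$n$.

Exchanging the two weights, or negating both, changes neither the oriented
lens space nor the displayed fraction. So we may assume that $u\equiv u'$.
Cancelling the common factor at a primitive $n$-th root of unity then gives
$v\equiv v'$.
\end{proof}

\end{document}
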